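\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,latexsym,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\newenvironment{proof}{\noindent {\bf Proof. }}{\hfill$\Box$\medskip}

\def \Z {{\mathbb Z}}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\cross}{cr}

\begin{document}

\title{Recognizing Pfaffian graphs in randomized polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that in randomized polynomial time one can decide whether an arbitrary graph has a Pfaffian orientation, and find one if it does. The same method recognizes Birkhoff--von Neumann graphs, solid bricks, and PM-compact graphs.
\end{abstract}

\section{Introduction}

An orientation of a graph is \emph{Pfaffian} if all perfect matchings appear with the same sign in the Pfaffian of its skew-symmetric adjacency matrix. With such an orientation, one determinant counts the perfect matchings. The \emph{Pfaffian recognition problem} asks whether a given graph has one. The question goes back to the 1960s, when Kasteleyn~\cite{Kasteleyn} proved that all planar graphs do. Its bipartite case is P\'olya's permanent problem. Little~\cite{Little} characterized that case by an excluded subgraph condition, and Robertson, Seymour, and Thomas~\cite{RST} and McCuaig~\cite{McCuaig} solved it in polynomial time through a structure theorem. The characterization and the algorithm were later extended to near-bipartite graphs~\cite{FL,ML}. In general graphs there are infinitely many minimal obstructions~\cite{NT}. Vazirani and Yannakakis~\cite{VY} showed that the problem is in {\sf coNP} and is equivalent to testing whether a given orientation is Pfaffian. Its complexity is a central open question of matching theory (cf.~\cite{Thomas,LM}), and to our knowledge no polynomial time algorithm, deterministic or randomized, has been given.

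This note gives a randomized polynomial time algorithm for all graphs. Its error is one-sided, so Pfaffian recognition is in {\sf coRP}. We also obtain such algorithms for two open recognition problems about the perfect matching polytope~\cite{CKWL,LM}. One asks whether the polytope is described by the degree and nonnegativity constraints alone; this includes the recognition of solid bricks. The other asks whether all its vertices are pairwise adjacent. We do not obtain deterministic algorithms for any of the three problems.

Our treatment of signs resembles the $k$-path algorithms of Koutis~\cite{Koutis} and Williams~\cite{Williams}, whose group algebra we use to check several orientations at once: if $g$ is a group element of order two, then $(1+g)^2=0$ in a group algebra of characteristic two. As in~\cite{Williams}, random weights from an extension field keep an even number of witnesses from cancelling. Here $g$ plays the role of a minus sign, and the witnesses are the matchings of the wrong sign.

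The closest earlier work is that of Bj\"orklund, Husfeldt, and Kaski~\cite{BHK}, who find shortest even directed cycles by comparing a permanent with a determinant in characteristic four. Chen et al.~\cite{Chen} evaluate the resulting polynomial directly in characteristic two. On bipartite graphs, our test of a single orientation amounts to theirs. That line of work builds on Valiant's algorithm for permanents modulo powers of two~\cite{Valiant} and its use for disjoint paths by Bj\"orklund and Husfeldt~\cite{BH}. Hirai and Namba~\cite{HN} extended it to hafnians, and their algorithm would give another way to evaluate the polynomial of Section~\ref{main} that lists the matchings of the wrong sign.

\section{Preliminaries}

Throughout, $G$ is a simple graph with vertex set $\{1,\ldots,n\}$ and a set $E$ of $m\geq1$ edges. We assume that $G$ has a perfect matching, since otherwise every orientation is Pfaffian. In particular $n$ is even. Sums over $M$ range over perfect matchings, and $z^M=\prod_{e\in M}z_e$.

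Two disjoint edges \emph{cross} if their ends alternate in the order $1,\ldots,n$. Let $\cross(M)$ be the number of crossing pairs in $M$. If $A$ is the skew-symmetric matrix with zero diagonal that has weights $z_e$ above the diagonal, and zeros for non-edges, then
\[
\Pf(A)=\sum_M(-1)^{\cross(M)}z^M,\qquad \Pf(A)^2=\det A
\]
(cf.~\cite{Stembridge}). Encode an orientation by $b\in GF(2)^E$, where $b_e=1$ if $e$ points from its larger end to its smaller end, and let $b(M)=\sum_{e\in M}b_e$. The sign of $M$ under this orientation is $(-1)^{\cross(M)+b(M)}$. So $b$ is Pfaffian iff there is a bit $c$ such that
\begin{equation}\label{goal}
\cross(M)\equiv b(M)+c \pmod 2\qquad\text{for all } M.
\end{equation}
The view of Pfaffian orientations through crossing parities is developed by Norine~\cite{Norine}.

We need one identity. For a vertex set $U$ of even size, let $A[U]$ be the principal submatrix on $U$ and $A-U$ the one on its complement. If $A$ is invertible over a commutative ring, then
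\begin{equation}\label{jacobi}
\Pf(A-U)=\pm\Pf(A)\,\Pf\bigl(A^{-1}[U]\bigr).
\end{equation}
Indeed, for a matrix of indeterminates the squares of the two sides agree, by Jacobi's identity for complementary minors. Hence (\ref{jacobi}) holds in the integral domain $\Z[z,1/\Pf(A)]$, and it specializes from there. We also use the Schwartz--Zippel Lemma: a nonzero polynomial of degree $d$ over a finite field $F$ vanishes at a uniform random point with probability at most $d/|F|$.

Set $\ell=\lceil\log_2 n\rceil+1$ and $F=GF(2^\ell)$, so that $|F|\geq 2n$. The group algebra $F[\Z_2^k]$ consists of formal $F$-linear combinations of elements of $\Z_2^k$, with the group operation written as multiplication. For $k=0$ it is just $F$. Summing the coefficients gives a ring homomorphism $\epsilon:F[\Z_2^k]\to F$. Every group element $g$ has $g^2=1$, and the characteristic is two, so $z^2=\epsilon(z)^2$ for every $z$. Thus $(1+g)^2=0$, and every $z$ with $\epsilon(z)\neq0$ has the inverse $z/\epsilon(z)^2$. In these rings signs disappear, and $\Pf(A)$ equals
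\[
P(z)=\sum_M z^M.
\]

\paragraph{Example} Of the three perfect matchings of $K_4$, only $\{13,24\}$ has a crossing. The polynomial $P$ cannot tell it from the others. But if we record its sign by the generator $g$ of $\Z_2$, we get
\[
x_{12}x_{34}+g\,x_{13}x_{24}+x_{14}x_{23}=P(x)+(1+g)\,x_{13}x_{24},
\]
and the negative matching appears alone as the coefficient of $1+g$.

\section{Algorithm for the Pfaffian Recognition Problem}\label{main}

Call a $GF(2)$-valued function $f$ on perfect matchings \emph{quadratic} if it is given in the form
\[
f(M)=\sum_{\{e,e'\}\subseteq M}f_{e,e'},
\]
with one bit $f_{e,e'}$ for each pair of disjoint edges. The parity of $\cross(M)$ is quadratic. Define
\[
S_f(z)=\sum_{\{e,e'\}}f_{e,e'}\sum_{M\supseteq\{e,e'\}}z^M=\sum_M f(M)\,z^M .
\]

\begin{proposition}\label{collapse}
For every $g\in\Z_2^k$, we have $\sum_M g^{f(M)}z^M=P(z)+(1+g)S_f(z)$.
\end{proposition}

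To see this, let $\eta=1+g$ and write $g^{f(M)}=\prod_{\{e,e'\}\subseteq M}(1+f_{e,e'}\eta)$. Since $\eta^2=0$, every term of the expansion that involves two or more pairs vanishes. The sign of a matching can therefore be handled one pair of edges at a time. This leads to an algorithm with the following behavior:

\begin{itemize}
\item if $G$ is Pfaffian, it always answers \emph{yes}, and with probability at least $1-2^{-m}$ the orientation it returns is Pfaffian;
\item if $G$ is not Pfaffian, it answers \emph{no} with probability at least $1-2^{-m}$.
\end{itemize}

The argument works for any quadratic function. Say that $(b,c)\in GF(2)^E\times GF(2)$ \emph{fits} $f$ if $f(M)=b(M)+c$ for all $M$.

\begin{theorem}\label{thm}
There is a randomized algorithm that, given $G$ and a quadratic function $f$, runs in $O((m^3+mn^3)\log^2 n)$ time and outputs a (possibly empty) affine subspace of $GF(2)^E\times GF(2)$. The subspace always contains all pairs that fit $f$. With probability at least $1-2^{-m}$, it contains no other pair.
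\end{theorem}

By (\ref{goal}), the recognition algorithm is the case where $f$ is the parity of $\cross$. It answers \emph{no} if the subspace is empty, and otherwise returns $b$ for some pair $(b,c)$ in it. We now prove the theorem.

\paragraph{Algorithm} {\em Choose $2m+1$ independent uniform points $x\in F^E$, and discard those at which $P(x)=0$. For each remaining point, invert the matrix $A$ with weights $x$ to obtain $B=A^{-1}$, compute $S_f(x)$, and form the equation
\begin{equation}\label{eq}
c+\sum_{e=ij\in E}b_e\,x_eB_{ij}=\frac{S_f(x)}{P(x)}
\end{equation}
in the unknown bits $b_e$ and $c$. Expand it in a basis of $F$ into $\ell$ linear equations over $GF(2)$. Output the solution space of all these equations.}

\paragraph{Runtime} The main task is to evaluate $S_f$, which may have exponentially many terms. We do this over any of our group algebras, although the algorithm above needs only $k=0$.

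\begin{proposition}\label{eval}
Let the weights $z_e\in F[\Z_2^k]$ satisfy $\epsilon(P(z))\neq0$. Then $P(z)$, $A^{-1}$ and $S_f(z)$ can be computed with $O(m^2+n^3)$ operations in $F[\Z_2^k]$.
\end{proposition}

\begin{proof}
The matrix $\epsilon(A)$ is nonsingular over $F$, since its determinant is $\epsilon(P(z))^2$. Hence Gaussian elimination on $A$ always finds an invertible pivot, and it yields $B=A^{-1}$ in $O(n^3)$ operations. The Pfaffian is computed similarly. Choose an invertible entry $A_{ij}$, and use $\Pf(A)=A_{ij}\Pf(A')$, where $A'$ is the Schur complement of $A[\{i,j\}]$.

Let $e=ij$ and $e'=uv$ be disjoint edges. The perfect matchings containing both correspond to the perfect matchings of $G-\{i,j,u,v\}$. So (\ref{jacobi}) gives
\[
\sum_{M\supseteq\{e,e'\}}z^M=z_ez_{e'}\,P(z)\,\bigl(B_{ij}B_{uv}+B_{iu}B_{jv}+B_{iv}B_{ju}\bigr).
\]
The value $S_f(z)$ is a sum of at most $m^2$ such expressions.
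\end{proof}

An operation in $F$ takes $O(\log^2 n)$ time, and testing $P(x)=0$ is a determinant computation. Thus all equations are formed in $O(m(m^2+n^3)\log^2n)$ time. The system has $O(m\ell)$ equations in $m+1$ unknowns, and is solved in $O(m^3\ell)$ time.

\paragraph{Correctness} For a pair $(b,c)$, let
\[
Q_{b,c}(x)=\sum_M\bigl(f(M)+b(M)+c\bigr)\,x^M .
\]
This polynomial has one monomial for each perfect matching on which the pair fails, and distinct matchings give distinct monomials. Hence $Q_{b,c}$ is identically zero iff $(b,c)$ fits $f$.

\begin{proposition}\label{same}
If $P(x)\neq0$, then $(b,c)$ satisfies {\rm(\ref{eq})} iff $Q_{b,c}(x)=0$.
\end{proposition}

\begin{proof}
For $e=ij$, identity (\ref{jacobi}) gives $\sum_{M\ni e}x^M=x_eB_{ij}P(x)$. Therefore
\[
Q_{b,c}(x)=S_f(x)+P(x)\Bigl(c+\sum_{e=ij\in E}b_e\,x_eB_{ij}\Bigr).
\]
Divide by $P(x)$, and recall that the characteristic is two.
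\end{proof}

So a pair that fits $f$ satisfies all the equations, whatever points are chosen. Now fix a pair that does not fit. Both $P$ and $Q_{b,c}$ are nonzero polynomials of degree $n/2$. By the Schwartz--Zippel Lemma, their product is nonzero at a random point with probability at least $1-n/|F|\geq1/2$. Such a point is not discarded, and by Proposition~\ref{same} its equation excludes $(b,c)$. Hence the pair survives all the points with probability at most $2^{-(2m+1)}$. There are $2^{m+1}$ pairs, so the probability that some pair survives without fitting $f$ is at most $2^{-m}$. This proves Theorem~\ref{thm}.

\begin{remark}\label{one}
To test one given pair $(b,c)$, a single point suffices. This takes $O((m^2+n^3)\log^2n)$ time, and detects a pair that does not fit with probability at least $1/2$.
\end{remark}

\paragraph{Constructing a Certificate} When $G$ is not Pfaffian, we can also find a proof that can be checked deterministically. First, given a pair that violates (\ref{goal}), we can find a matching on which it fails. Go through the edges, and delete each one if such a matching still exists without it. Each decision uses $O(m)$ repetitions of the test in Remark~\ref{one}. With high probability, the edges left at the end form the desired matching.

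Now keep a list of perfect matchings, initially empty. While the equations (\ref{goal}) for the listed matchings have a solution $(b,c)$, find a matching on which this solution fails and add it to the list. Each round strictly shrinks an affine space of dimension at most $m+1$. We end with at most $m+2$ perfect matchings to which no orientation gives equal signs.

\paragraph{Several Orientations} The perfect matchings of a non-Pfaffian graph are often counted by a linear combination of several Pfaffians, as for graphs on surfaces. The larger group algebras let us decide whether given orientations $b^1,\ldots,b^k$ suffice for this.

Let $v_e=(b^1_e,\ldots,b^k_e)\in\Z_2^k$ and $g=(1,\ldots,1)\in\Z_2^k$. The group element $g^{\cross(M)}\prod_{e\in M}v_e$ lists the $k$ signs of $M$. Put $z_e=x_ev_e$. Then the coefficient of $s\in\Z_2^k$ in $\sum_M g^{\cross(M)}z^M$ is the sum of $x^M$ over the matchings with sign vector $s$. Propositions~\ref{collapse} and~\ref{eval} evaluate all these coefficients at any $x$ with $P(x)\neq0$. As before, each nonzero coefficient is detected by a random point with probability at least $1/2$. So $k+m$ points reveal the set of sign vectors that occur, with probability at least $1-2^{-m}$ and in $4^kn^{O(1)}$ time. It remains to solve the rational equations $\sum_i a_i(-1)^{s_i}=1$, one for each vector $s$ that occurs, for the coefficients $a_1,\ldots,a_k$.

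\section{Algorithms for Two Polytope Problems}

A \emph{conformal bicycle} is a pair of vertex-disjoint cycles whose removal, with their vertices, leaves a graph that has a perfect matching. Since $n$ is even, the two cycles have the same parity, and we call the bicycle \emph{odd} or \emph{even} accordingly.

The graph $G$ is \emph{PM-compact} if every two vertices of its perfect matching polytope are adjacent. Two perfect matchings are adjacent iff their symmetric difference is a single cycle~\cite{Chvatal}. So $G$ is PM-compact iff it has no even conformal bicycle.

The graph is \emph{Birkhoff--von Neumann} if its perfect matching polytope consists of all nonnegative edge weightings that sum to one at each vertex. By a theorem of Balas~\cite{Balas}, this holds iff $G$ has no odd conformal bicycle.\footnote{Here is the reason. The extreme weightings correspond to partitions of the vertices into edges of weight $1$ and odd cycles of weight $1/2$. Suppose one has more than two odd cycles, and shrink them all. Since $G$ has a perfect matching, Edmonds' shrinking lemma gives an augmenting path between two shrunken cycles. Augmenting removes exactly those two. Repeat until two are left.} A \emph{brick} is a $3$-connected graph that has a perfect matching after the deletion of any two vertices. By a theorem of Reed and Wakabayashi (cf.~\cite{CLM}), the \emph{solid} bricks are exactly the bricks with no odd conformal bicycle. Carvalho et al.~\cite{CKWL} characterized the matching covered graphs that have neither kind of bicycle, and left the two separate recognition problems open.

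\begin{theorem}\label{bicycle}
The problems of deciding whether $G$ has an odd conformal bicycle, and whether it has an even one, are both in {\sf RP}. Hence the recognition problems for Birkhoff--von Neumann graphs, solid bricks, and PM-compact graphs are in {\sf coRP}.
\end{theorem}

Here we carry the expansion behind Proposition~\ref{collapse} two terms further. Write $F=GF(2)[t]/(h)$, lift $h$ to a monic integer polynomial, and let $R=\Z[t]/(16,h)$. Then $R/2R=F$. The sign $-1=1-2$ takes the place of $g=1+\eta$, and $2^4=0$ takes the place of $\eta^2=0$. The case $f=0$ of the next statement is essentially the hafnian algorithm of Hirai and Namba~\cite{HN}.

\begin{proposition}\label{lift}
For any graph with edge weights $z_e\in R$ and any quadratic function $f$, the sum $\sum_M(-1)^{f(M)}z^M$ can be computed in polynomial time.
\end{proposition}

\begin{proof}
Let $\mathcal P$ be the set of pairs of edges that have coefficient $1$ in the quadratic function $f+\cross$. Then in $R$,
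\[
(-1)^{f(M)}=(-1)^{\cross(M)}\prod_{p\in\mathcal P,\ p\subseteq M}(1-2)
=(-1)^{\cross(M)}\sum_{\substack{\mathcal S\subseteq\mathcal P,\ |\mathcal S|\leq3\\ \bigcup\mathcal S\subseteq M}}(-2)^{|\mathcal S|}.
\]
There are polynomially many sets $\mathcal S$. For each we need $\sum_{M\supseteq X}(-1)^{\cross(M)}z^M$, where $X=\bigcup\mathcal S$. This sum is zero unless $X$ is a matching. If it is one, the sum is the Pfaffian obtained by setting to zero the weight of every edge outside $X$ that touches $X$. Pfaffians can be computed with polynomially many ring operations and no divisions~\cite{MSV}.
\end{proof}

We now prove Theorem~\ref{bicycle}. A \emph{cover} $C$ is a spanning subgraph of $G$ whose components are single edges and cycles. Let $\lambda(C)$ be its number of cycles. Let $x^C$ be the product of $x_e$ over the edges in cycles and $x_e^2$ over the single edges. Distinct covers have distinct monomials, all of degree $n$. Let $W_{\rm odd}$ be the sum of $x^C$ over the covers with exactly two cycles, both odd, and define $W_{\rm even}$ likewise. These polynomials are nonzero over $F$ exactly when the corresponding bicycles exist.

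Let $\sigma$ range over the permutations of the vertices such that $u\sigma(u)$ is an edge for every $u$. Each $\sigma$ determines a cover, and a cover $C$ arises from $2^{\lambda(C)}$ permutations, one for each way of directing its cycles. Write $\lambda(\sigma)=\lambda(C)$ and $x^\sigma=\prod_u x_{u\sigma(u)}=x^C$. Consider the following four polynomials over $\Z$:
\begin{align*}
T_1&=\sum_\sigma x^\sigma=\sum_C2^{\lambda(C)}x^C, &
T_2&=\sum_\sigma(-1)^{\lambda(\sigma)}x^\sigma=\sum_C(-2)^{\lambda(C)}x^C,\\
T_3&=\Bigl(\sum_Mx^M\Bigr)^2=\sum_{C\text{ has no odd cycle}}2^{\lambda(C)}x^C, &
T_4&=\sum_M(x^M)^2=\sum_{\lambda(C)=0}x^C .
\end{align*}
The formula for $T_3$ holds because the union of two perfect matchings is a cover with no odd cycle, and each of its cycles can be divided between the two matchings in two ways.

All four can be evaluated over $R$ by Proposition~\ref{lift}. For $T_3$ and $T_4$, apply it to $G$ with $f=0$ and weights $x_e$ or $x_e^2$. For $T_1$ and $T_2$, use the bipartite graph that has edges $uv'$ and $vu'$, both of weight $x_{uv}$, for every $uv\in E$. Its perfect matchings are the permutations $\sigma$, so $f=0$ gives $T_1$. Suppose $\sigma$ has $\tau$ cycles of length two. It has no fixed points, so its number of inversions is congruent modulo $2$ to $n-\lambda(\sigma)-\tau$. Hence $\lambda(\sigma)$ has the same parity as $\tau$ plus the number of inversions. Both of these count pairs of matching edges, so the parity of $\lambda(\sigma)$ is quadratic. This gives $T_2$.

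\begin{proposition}\label{cong}
$T_1-T_3\equiv4W_{\rm odd}\pmod 8$, and $T_2-T_1+2T_3-2T_4\equiv8W_{\rm even}\pmod{16}$.
\end{proposition}

\begin{proof}
Every cover has an even number of odd cycles, since $n$ is even. If $\lambda(C)\leq2$, the coefficients of $x^C$ are as follows.
\[
\begin{array}{l|cccc|cc}
\text{cycles of }C & T_1&T_2&T_3&T_4& T_1-T_3 & T_2-T_1+2T_3-2T_4\\ \hline
\text{none} &1&1&1&1&0&0\\
\text{one, even} &2&-2&2&0&0&0\\
\text{two, odd} &4&4&0&0&4&0\\
\text{two, even} &4&4&4&0&0&8
\end{array}
\]
If $\lambda(C)\geq3$, its coefficients in $T_1$ and $T_3$ are divisible by $8$, and its coefficient in $T_4$ is zero. Its coefficient in $T_2-T_1$ is $0$ or $-2^{\lambda(C)+1}$, which is divisible by $16$.
\end{proof}

To finish, choose a uniform point $x\in F^E$, lift it arbitrarily to $R^E$, and evaluate $T_1,\ldots,T_4$. Elements of $R$ are vectors of $\ell$ coefficients modulo $16$. By Proposition~\ref{cong}, dividing the two combinations coefficientwise by $4$ and by $8$, and reducing modulo $2$, gives $W_{\rm odd}(x)$ and $W_{\rm even}(x)$ in $F$. Each value is zero if there is no bicycle of its kind. Otherwise it is nonzero with probability at least $1-n/|F|\geq1/2$. This proves Theorem~\ref{bicycle}.

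\section{Conclusion}

Two questions seem the most natural ones to pursue next.

\begin{itemize}
\item Is Pfaffian recognition in {\sf P}, or at least in {\sf NP}? We find certificates only for non-Pfaffian graphs. By the procedure that constructs them, a deterministic identity test for the polynomials $Q_{b,c}$ would give a deterministic algorithm. The same question arises for $W_{\rm odd}$ and $W_{\rm even}$.

\item For fixed $k$, can one decide in polynomial time whether the perfect matching polynomial of a graph is a linear combination of the Pfaffians of $k$ orientations? We can check $k$ given orientations. Finding a single orientation was possible because (\ref{goal}) is linear in $b$, and we know of no such linear description for several.
\end{itemize}

\end{document}
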